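\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
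\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Approximation of curves, local constancy of R-equivalence]
{Uniform approximation of curves and local constancy of R-equivalence and zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

How precisely must the equations of a $p$-adic variety be known in order to decide which of its points are joined by rational curves? Two examples show what is involved. Let $p$ be odd and let $b\in\ZZ_p^\times$ be a non-square. The conic
$$x^2-by^2=p^jz^2$$
has a $\QQ_p$-point if and only if $j$ is even. Adding a multiple of $p^{j+1}$ to the coefficient $p^j$ multiplies it by a square and gives an isomorphic conic. The equation modulo $p^j$, on the other hand, does not distinguish $j$ from $j+1$. So a finite precision suffices, but it has to grow linearly with the valuation of the discriminant.

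Now add $p^k$ times a cubic form to the equation
$$x^3+y^3+z^3+pw^3=0.$$
Cubic surfaces have moduli, so in general no change of coordinates undoes the perturbation. For large $k$, Hensel's lemma still matches the points of the two surfaces. If two points of the original surface are joined by a rational curve, deformation theory joins their counterparts once $k$ is large in terms of that curve. The converse is harder. To show that points which are not joined remain so, one must carry curves from all the perturbed surfaces back to the original one. Nothing is known in advance about the degree or the reduction of these curves, and $k$ has to be chosen first. We show that this is possible for all separably rationally connected varieties.

Two $K$-points of a proper variety $X$ are \emph{directly R-equivalent} if they are the images of $(1:0)$ and $(0:1)$ under a $K$-morphism $\PP^1\to X$. This generates \emph{R-equivalence}, with set of classes $X(K)/R$. A morphism $\varphi:\PP^1\to X$ to a smooth variety is \emph{very free} if $\varphi^*T_X$ is ample. We call $X$ \emph{separably rationally connected}, or \emph{SRC}, if it is smooth, projective and geometrically connected and has a very free curve over the algebraic closure. In characteristic zero these are the smooth projective rationally connected varieties. The following theorem is proved in \S\ref{sec-application}.

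\begin{theorem}\label{thm-intro}
Let $K$ be a complete discretely valued field and $X\to Y$ a smooth projective morphism of finite type $K$-schemes with SRC fibres. Every $y\in Y(K)$ has a neighbourhood $V\subset Y(K)$ in the valuation topology such that, for all $y'\in V$ and all finite extensions $L/K$, there are
\begin{enumerate}
\item a bijection $X_y(L)/R\to X_{y'}(L)/R$, and
\item a degree preserving isomorphism $\CH_0(X_{y}\otimes_KL)\to\CH_0(X_{y'}\otimes_KL)$.
\end{enumerate}
Moreover, the pairs of points that are R-equivalent in their fibre form an open and closed subset of $(X\times_YX)(K)$.
\end{theorem}

Both maps send a point to a nearby point. There is no hypothesis on the reduction of the fibres, on the characteristic or on the residue field.

For a local field $K$, Koll\'ar proved that $X_y(K)/R$ is finite \cite[Cor.~1.5]{Ko99} and that its cardinality is upper semicontinuous in $y$ \cite[Thm.~3]{Ko04}. In \cite[Rem.~4]{Ko04} he predicted that this cardinality is locally constant, and likewise that of the degree zero part $A_0(X_y)$ of $\CH_0(X_y)$. His specialization theorem \cite[Thm.~2]{Ko04}, which extends work with Szab\'o \cite{KS03}, covers fibres with smooth SRC reduction. Pirutka \cite{Pi12} used the descent method to prove the prediction on R-equivalence for certain families of geometrically rational varieties in characteristic zero. Theorem~\ref{thm-intro} gives both predictions in general.

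\begin{corollary}
In the situation of Theorem~\ref{thm-intro}, let $K$ be a non-archimedean local field. Then the number $|X_y(K)/R|$ and the isomorphism class of $A_0(X_y)$ are locally constant on $Y(K)$.
\end{corollary}

This is a counterpart of Kisin's local constancy theorem for Galois representations \cite{Ki99}. For R-equivalence we can also change the ground field, as in the theory of close local fields \cite{De84}.

\begin{theorem}\label{thm-close}
Let $(\fo,\fm)$ be a complete discrete valuation ring with fraction field $K$, and let $\cX\subset\PP^n_\fo$ be closed and $\fo$-flat with SRC generic fibre $X$. There is an integer $k>0$ with the following property. Let $(\fo',\fm')$ be another complete discrete valuation ring, with fraction field $K'$, and let $\cX'\subset\PP^n_{\fo'}$ be closed and $\fo'$-flat. Suppose that some isomorphism $\fo/\fm^k\cong\fo'/(\fm')^k$ identifies the reductions of $\cX$ and $\cX'$ as subschemes of $\PP^n$. Then the generic fibre $X'$ of $\cX'$ is SRC and there is a bijection $X(K)/R\to X'(K')/R$.
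\end{theorem}

For example, $K$ may be a Laurent series field over $\FF_q$ and $K'$ a sufficiently ramified $p$-adic field with residue field $\FF_q$.

Both theorems rest on Theorem~\ref{thm-curves}. It says that an approximate map from a curve to an SRC variety is close to a true one, with a loss of precision that does not depend on the curve. To prove it we attach very free curves and form a comb, as in \cite{KMM92,GHS03,Ko04}; complex analytic approximation theorems obtained by grafting spheres are in \cite{Go12,DGX26}. Our combs live on a thickened special fibre, where the attached curves may degenerate and the obstruction module need not vanish. The main point is that it can be annihilated by a fixed power of the discriminant. This allows an order by order correction with bounded loss, a technique used by Elkik \cite{El73} and, for isomorphisms of flat families, by Ruddat \cite[\S3]{Ru18}.

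\section{Uniform approximation results}\label{sec-results}

We state one approximation theorem for points and one for curves. They are proved in \S\ref{sec-proofs} and used in \S\ref{sec-compare} to compare congruent fibres. If $t$ is a function on a scheme $Z$, then $Z_k$ denotes the closed subscheme defined by $t^k$.

\begin{setup}\label{setup}
Let $\Lambda$ be a Noetherian ring, $t\in\Lambda$, and $\cX$ a projective $\Lambda$-scheme that is smooth with SRC fibres over $\Lambda[1/t]$. All morphisms to $\cX$ are understood to be $\Lambda$-morphisms.

A \emph{test ring} is a $\Lambda$-algebra $\fo$ which is a complete discrete valuation ring and in which $t$ is neither zero nor a unit. If $K$ is its fraction field, then $X_K=\cX\otimes_\Lambda K$ is SRC and $\cX(\fo)=X_K(K)$. A \emph{curve over $\fo$} is a normal, integral, flat and projective $\fo$-scheme $\cC$ with one-dimensional generic fibre.
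\end{setup}

\begin{theorem}[\bf points]\label{thm-points}
There is $N>0$ such that the following holds for every test ring $\fo$.
\begin{enumerate}
\item If $k>2N$, every point of $\cX(\fo/t^k)$ is congruent modulo $t^{k-N}$ to a point of $\cX(\fo)$.
\item Two points of $\cX(\fo)$ that are congruent modulo $t^N$ are R-equivalent in $X_K(K)$.
\end{enumerate}
\end{theorem}

Part (1) is a standard form of Hensel's lemma, cf.\ \cite{El73}. Part (2) is a uniform version of the openness of R-equivalence classes \cite[Cor.~1.5]{Ko99}. The next statement is the main one.

\begin{theorem}[\bf curves]\label{thm-curves}
There is $N>0$, depending only on $(\Lambda,t,\cX)$, with the following property. Let $\cC$ be a curve over a test ring, $\Sigma\subset\cC$ a finite set of closed points, and $f:\cC_k\to\cX$ a morphism with $k>2N$. Then there are an open set $U\subset\cC$ containing $\Sigma$, whose complement is a finite set of closed points, and a morphism $f':U\to\cX$ that agrees with $f$ on $U_{k-N}$.
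\end{theorem}

Closed points of $\cC$ lie on the special fibre, so $f'$ is defined on the whole generic fibre. The constant $N$ is independent of the test ring, of the genus and the reduction of $\cC$, and of the degree of $f$. Both theorems remain true when $N$ is increased.

\begin{remark}
Theorem~\ref{thm-curves} fails without rational connectedness. Let $\cX$ be the Legendre family of elliptic curves over $\ZZ_p[\lambda,1/\lambda(\lambda-1)]$, with $p$ odd and $t=p$. The fibres at $\lambda\equiv\lambda'\bmod p^k$ are isomorphic modulo $p^k$. An approximation of this isomorphism would make the generic fibres isogenous, which for given $\lambda$ happens for only countably many $\lambda'$.
\end{remark}

\section{Proofs of the approximation results}\label{sec-proofs}

We first recall what we need about very free curves and ultraproducts. The use of ultraproducts for uniform approximation statements goes back to \cite{BDLD79}.

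\subsection{Existence of very free curves}\label{ss-exist}
A field $\kappa$ is \emph{large} if every smooth $\kappa$-curve with a $\kappa$-point has infinitely many. The fraction field of a henselian local domain which is not a field is large, see \cite[2.3]{Ko99}. If $\kappa$ is large, $X$ is SRC over $\kappa$ and $x\in X(\kappa)$, then there is a very free $\kappa$-morphism $\varphi:\PP^1\to X$ with $\varphi(1:0)=x$ \cite[Thm.~1.4, Rem.~1.10]{Ko99}.

\subsection{Deformations of very free curves}\label{ss-deform}
The very free morphisms from $\PP^1$ to the fibres of $\cX[1/t]$ form an open subscheme of the relative Hom scheme. Evaluation at $(1:0)$ and $(0:1)$ is a smooth morphism from this subscheme to $\cX[1/t]\times_{\Lambda}\cX[1/t]$, because $H^1(\PP^1,\varphi^*T_{\cX/\Lambda}(-2))=0$ \cite[II.1.7]{Ko96}.

Let $A$ be a henselian local $\Lambda[1/t]$-algebra with residue field $\kappa$. Every point of $\cX(\kappa)$ lifts to $\cX(A)$. By the above, every very free curve over $\kappa$ lifts to a morphism $\PP^1_A\to\cX$ with arbitrarily prescribed lifts of its values at $(1:0)$ and $(0:1)$.

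\subsection{Ultraproducts}\label{ss-ultra}
Let $\fo_1,\fo_2,\dots$ be test rings and $\fo^*$ their ultraproduct for a non-principal ultrafilter. By \L o\'s's theorem, a first-order statement with coefficients in $\Lambda$ holds for a tuple in $\fo^*$ if and only if it holds for almost all components of the tuple. The same applies to the fraction fields. In particular, $\fo^*$ is a henselian valuation ring in which $t$ is neither zero nor a unit.

The ideal $\fp=\bigcap_{c\ge0}t^c\fo^*$ is prime, it does not contain $t$, and every element outside it divides a power of $t$. Hence
$$A:=\fo^*[1/t]=\fo^*_\fp$$
is local with maximal ideal $\fp$. The valuation rings $A$ and $\fo^*/\fp$ are henselian \cite[Cor.~4.1.4]{EP05}, and the second is not a field. So the residue field $\kappa$ of $A$, which is the fraction field of $\fo^*/\fp$, is large. Thus \S\ref{ss-exist} and \S\ref{ss-deform} both apply.

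\subsection{The linearized equations}
It suffices to prove Theorems~\ref{thm-points} and~\ref{thm-curves} for $\cX\times\PP^1$, since $\cX$ is a retract of it. For the rest of this section we therefore assume that
$$\cX=\cY\times\PP^1\subset\PP^n_\Lambda,$$
embedded by the Segre product of a projective embedding of $\cY$ and the identity of $\PP^1$. The extra factor will make the bundle $\cT$ in Lemma~\ref{lem-local} ample on very free curves.

Choose a presentation of the ideal sheaf of $\cX$,
$$\cO(-e-e')^{\oplus r'}\to\cO(-e)^{\oplus r}\to\cI\to0,$$
with $e,e'\ge1$, and set $\ell=e+e'$. It gives a column $E$ of $r$ forms of degree $e$ and an $r'\times r$ matrix $S$ of forms of degree $e'$ with $SE=0$. Let $J$ be the Jacobian matrix of $E$.

Let $Z$ be a $\Lambda$-scheme with a line bundle $\cM$. We call $F\in H^0(Z,\cM)^{n+1}$ a \emph{solution} if $E(F)=0$. If its entries have no common zero, we call $F$ \emph{unimodular}; it then defines a morphism $Z\to\cX$. Differentiating $SE=0$ shows that $S(F)J(F)=0$ for every solution. So for every line bundle $\cA$ on $Z$ we have a complex
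$$\cK(F,\cA):\quad(\cM\otimes\cA)^{\oplus(n+1)}\xrightarrow{J(F)}(\cM^{e}\otimes\cA)^{\oplus r}\xrightarrow{S(F)}(\cM^{\ell}\otimes\cA)^{\oplus r'}.$$
Let $\Gamma(F,\cA)$ be its complex of global sections and $T^1(F,\cA)$ the middle cohomology of $\Gamma(F,\cA)$.

A three-term complex of modules or sheaves with maps $\partial,\rho$ is \emph{$h$-split} if there are linear maps $\alpha,\beta$ with $\partial\alpha+\beta\rho=t^h\id$ on the middle term. This property is preserved by every base change, and it implies that $t^h$ kills the middle cohomology. By homogeneity,
\begin{equation}\label{eq-scale}
J(t^cF)\,t^{c(e'+1)}\alpha+t^{ce}\beta\,S(t^cF)=t^{c\ell}\big(J(F)\alpha+\beta S(F)\big).
\end{equation}
So replacing $F$ by $t^cF$ turns an $h$-split complex into an $(h+c\ell)$-split one.

\begin{lemma}\label{lem-local}
Let $z$ be the solution on $\cX$ given by the coordinates of $\PP^n$.
\begin{enumerate}
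\item There is $a\ge1$ such that $\cK(z,\cO)$ is $a$-split on each standard affine chart.
\item Over $\Lambda[1/t]$, the kernel $\cT$ of $J(z)$ is a vector bundle whose formation commutes with pull-back, and there is an exact sequence
$$0\to\pr_2^*\cO_{\PP^1}(1)^{\oplus2}\to\cT\to\pr_1^*T_{\cY/\Lambda}\to0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Work first over $\Lambda[1/t]$, where $\cX$ is smooth. Then $\cI/\cI^2$ is locally free, so its presentation splits on affine open sets. Dually, $\ker S(z)$ is the normal bundle $\cN$, it is a direct summand on affine open sets, and $S(z)$ is split injective on a complement. The map $J(z)$ is the composite of the surjections $\cO(1)^{\oplus(n+1)}\to T_{\PP^n}|_\cX\to\cN$ with the inclusion of $\cN$. Hence the complex is $0$-split on each chart after inverting $t$. Clearing denominators gives (1).

The first part of (2) holds because $\cT$ is the kernel of a surjection onto the subbundle $\cN$. The Euler sequence gives $0\to\cO\to\cT\to T_{\cX/\Lambda}\to0$. The fibres of $\pr_1$ are lines in $\PP^n$, and they correspond to the subbundle $\pr_1^*\cO_\cY(-1)^{\oplus2}$ of $\cO^{\oplus(n+1)}$. So the preimage of $\pr_2^*T_{\PP^1}$ in $\cT$ is $\pr_1^*\cO_\cY(-1)^{\oplus2}\otimes\cO(1)=\pr_2^*\cO_{\PP^1}(1)^{\oplus2}$.
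\end{proof}

We fix $a$ as in the lemma. The next statement is the order by order correction of \cite{El73} and \cite[\S3]{Ru18}, adapted to sections that are kept fixed along a divisor.

\begin{proposition}[Correcting approximate solutions]\label{prop-newton}
Let $Z$ be flat and projective over a test ring $\fo$. Let $H\subset Z$ be an effective Cartier divisor, possibly empty, and $\cM$ a line bundle with $H^1(Z,\cM(-H))=0$. Let $m>2h\ge0$ and let $F\in H^0(Z,\cM)^{n+1}$ satisfy
$$E(F)\in t^mH^0(Z,\cM^e(-H))^r,\qquad t^h\,T^1\big(F|_{Z_{h+1}},\cO(-H)|_{Z_{h+1}}\big)=0.$$
Then there is a solution $F'\in F+t^{m-h}H^0(Z,\cM(-H))^{n+1}$.
\end{proposition}

\begin{proof}
Write $E(F)=t^mw$ with $w\in H^0(Z,\cM^e(-H))^r$. Since $t$ is a non-zero-divisor on $Z$, the identity $SE=0$ gives $S(F)w=0$. By assumption, the restriction of $t^hw$ to $Z_{h+1}$ lies in the image of $J(F)$. Sections of $\cM(-H)$ lift from $Z_{h+1}$ to $Z$ because $H^1(Z,\cM(-H))=0$. So there is $\xi\in H^0(Z,\cM(-H))^{n+1}$ with
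$$t^hw-J(F)\xi\in t^{h+1}H^0(Z,\cM^e(-H))^r.$$
Set $F_1=F-t^{m-h}\xi$. Taylor expansion gives
$$E(F_1)=t^{m-h}\big(t^hw-J(F)\xi\big)+t^{2(m-h)}Q,$$
where every term of $Q$ contains an entry of $\xi$ and hence vanishes on $H$. As $2(m-h)\ge m+1$, we get $E(F_1)\in t^{m+1}H^0(Z,\cM^e(-H))^r$. As $m-h\ge h+1$, the restrictions of $F_1$ and $F$ to $Z_{h+1}$ agree. Thus $F_1$ satisfies the hypotheses with $m+1$ in place of $m$. We iterate. The resulting sequence converges in the finite $\fo$-module $H^0(Z,\cM)^{n+1}$, and its limit is as required.
\end{proof}

Taking $Z=\Spec\fo$, $H=\emptyset$ and $h=a$, we obtain the following.

\begin{corollary}\label{cor-hensel}
Let $\fo$ be a test ring and $k>2a$. Every unimodular solution in $(\fo/t^k)^{n+1}$ is congruent modulo $t^{k-a}$ to a unimodular solution in $\fo^{n+1}$.
\end{corollary}

\subsection{Teeth of bounded level}
A very free curve on $X_K$ need not extend to a morphism on $\PP^1_\fo$. We therefore allow solutions with common zeros and measure how degenerate they are.

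\begin{definition}
Let $B$ be a $\Lambda$-algebra and $x\in B^{n+1}$ a solution. A \emph{tooth of level $c$ at $x$} is a vector $\Phi\in B[u,v]^{n+1}$ of forms of some degree $d\ge2$ such that
\begin{enumerate}
\item $E(\Phi)=0$, so $\Phi$ is a solution on $\PP^1_B$ with values in $\cO(d)$,
\item $\Phi\equiv t^cx\,u^d$ modulo $v^2$, and
\item the complex of free $B$-modules $\Gamma(\Phi,\cO(-2))$ is $c\ell$-split.
\end{enumerate}
\end{definition}

Teeth are preserved by base change. By \eqref{eq-scale}, if $\Phi$ has level $c$, then $t\Phi$ has level $c+1$. For given $c$ and $d$, the three conditions are finitely many polynomial equations over $\Lambda$ in $x$, the coefficients of $\Phi$ and the entries of $\alpha,\beta$.

\begin{proposition}[Existence of teeth]\label{prop-teeth}
There is $c\ge1$ such that, for every test ring $\fo$, every unimodular solution $x\in\fo^{n+1}$ has a tooth of level $c$.
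\end{proposition}

\begin{proof}
Otherwise there are test rings $\fo_i$ and unimodular solutions $x_i\in\fo_i^{n+1}$ with no tooth of level at most $i$. Use the notation of \S\ref{ss-ultra} and let $x=(x_i)$, a unimodular solution over $\fo^*$. By \S\ref{ss-exist} and \S\ref{ss-deform}, there is a morphism $\PP^1_A\to\cX$ that sends $(1:0)$ to the point $x$ and is very free over $\kappa$. Let $\varphi$ be its composite with $(u:v)\mapsto(u^2:v^2)$. The reduction $\bar\varphi$ of $\varphi$ over $\kappa$ is again very free. In particular $\pr_2\circ\bar\varphi$ is not constant. Since $A$ is local, $\varphi$ is given by a vector $\Phi$ of forms of some degree $d\ge2$ that are polynomials in $u^2,v^2$. After scaling by a unit, $\Phi\equiv xu^d$ modulo $v^2$.

By Lemma~\ref{lem-local}(2), $\bar\varphi^*\cT$ is an extension of ample bundles, so $H^1(\PP^1_\kappa,\bar\varphi^*\cT(-2))=0$. By Lemma~\ref{lem-local}(1), the complex of sheaves $\cK(\Phi,\cO(-2))\otimes_A\kappa$ is exact in the middle. It follows that $\Gamma(\Phi,\cO(-2))\otimes_A\kappa$ is exact in the middle.

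Write $\partial,\rho$ for the maps of $\Gamma(\Phi,\cO(-2))$. As $A$ is local, we can decompose the middle term as $M\oplus M'$, where $M$ lies in the image of $\partial$ and reduces to the image of $\partial\otimes\kappa$. Then $\rho$ vanishes on $M$. Its restriction to $M'$ is injective modulo $\fp$ and therefore split injective. So there are $A$-linear maps $\alpha,\beta$ with $\partial\alpha+\beta\rho=\id$.

For large $c$, all of $t^c\Phi$, $t^{c(e'+1)}\alpha$ and $t^{ce}\beta$ have coefficients in $\fo^*$. By \eqref{eq-scale}, $t^c\Phi$ is a tooth of level $c$ at $x$ over $\fo^*$. By \L o\'s's theorem, $x_i$ has a tooth of level $c$ for infinitely many $i$, a contradiction.
\end{proof}

\subsection{Approximation of points and curves}

\begin{proof}[Proof of Theorem~\ref{thm-points}]
Part (1) is Corollary~\ref{cor-hensel}. If (2) fails, there are test rings $\fo_i$ and points $x_i,x_i'\in\cX(\fo_i)$ that are congruent modulo $t^i$ but not R-equivalent. They define points $x,x'\in\cX(A)$ with the same reduction $\bar x\in\cX(\kappa)$. Choose a very free curve over $\kappa$ with value $\bar x$ at $(1:0)$, and a lift $x''\in\cX(A)$ of its value at $(0:1)$. By \S\ref{ss-deform}, this curve has one lift joining $x$ to $x''$ and another joining $x'$ to $x''$. The existence of two such morphisms of given degree over the fraction field is a first-order condition on $x$ and $x'$. Hence $x_i$ and $x_i'$ are R-equivalent for almost all $i$, a contradiction.
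\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-curves}]
With $a$ from Lemma~\ref{lem-local} and $c$ from Proposition~\ref{prop-teeth}, set
$$h=a+2c\ell,\qquad m=2h+1,\qquad N=m+c.$$
Let $\cC,\Sigma,k,f$ be given, over a test ring $\fo$, and set $\nu=k-m$. Then $\nu>m$.

The special fibre of $\cC$ has dimension one, so there is no obstruction to lifting line bundles. By Grothendieck's existence theorem, $f^*\cO(1)$ extends to a line bundle $\cL$ on $\cC$. Thus $f$ is given by a unimodular solution $x\in H^0(\cC_k,\cL)^{n+1}$.

\smallskip
\noindent\emph{Step 1: teeth over a dense open set.}
Let $\eta$ be a generic point of the special fibre and trivialize $\cL$ near $\eta$. Since $\cC$ is normal, the completed local ring $\widehat\cO_{\cC,\eta}$ is a test ring. As $k>2a$ and $k-a\ge m$, Corollary~\ref{cor-hensel} gives a unimodular solution over this ring that is congruent to $x$ modulo $t^m$. Apply Proposition~\ref{prop-teeth} to it and reduce modulo $t^m$. We get a tooth of level $c$ at $x$ over $\cO_{\cC_m,\eta}$, of some degree $d_\eta$.

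This tooth spreads out to an affine neighbourhood $\Omega_\eta$ of $\eta$ in $\cC_m$. We may assume that the $\Omega_\eta$ are pairwise disjoint, avoid $\Sigma$, and lie in the open sets on which $\cL$ was trivialized. Their union $\Omega$ has finite complement in $\cC_m$.

\smallskip
\noindent\emph{Step 2: the points of attachment.}
Let $\cA$ be a high power of an ample line bundle on $\cC$. We claim that the following hold.
\begin{enumerate}
\item[(a)] There is $g\in H^0(\cC,\cA)$ whose divisor $D$ meets $\cC_1$ in a finite subset of $\Omega$.
\item[(b)] $H^1(\cC_1,\cL\otimes\cA)=0$.
\item[(c)] $t^{a+c\ell}$ kills $T^1(t^cx|_{\cC_{h+1}},\cA)$.
\end{enumerate}
For (a), choose $g$ non-vanishing at the points of $\cC_m\setminus\Omega$ and at one closed point of each component of the special fibre. Statement (b) is Serre vanishing. For (c), the complex $\cK(t^cx|_{\cC_{h+1}},\cO)$ is locally $(a+c\ell)$-split, by Lemma~\ref{lem-local}(1) and \eqref{eq-scale}. So its middle cohomology sheaf $\cH$ is killed by $t^{a+c\ell}$. By Serre vanishing, the module in (c) equals $H^0(\cC_{h+1},\cH\otimes\cA)$ for all high powers $\cA$.

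The scheme $D$ is finite over the complete ring $\fo$. It is therefore a disjoint union of local schemes $D_P$, indexed by the points $P\in D\cap\cC_1$. Trivialize $\cA$ near each $P$ and put
$$B_{P,i}=\cO_{\cC,P}/(g,t^i).$$
For $P\in\Omega_\eta$ put $d_P=d_\eta$. The tooth from Step 1 restricts to a tooth of level $c$ over $B_{P,m}$, which we write as
\begin{equation}\label{eq-tooth}
\Phi_P=t^cx\,u^{d_P}+v^2\Psi_P.
\end{equation}

\smallskip
\noindent\emph{Step 3: the comb.}
Let $\pi:Z\to\cC$ be the blow-up of $D\cap\cC_\nu$. It is integral, hence flat over $\fo$. The ring $\cO_{\cC,P}$ is normal of dimension two, so $g,t^\nu$ is a regular sequence in it. Over a small neighbourhood of $P$ we therefore have
$$Z=\{gv=t^\nu u\}\subset\cC\times\PP^1.$$
Let $H\subset Z$ be the Cartier divisor given by $v=0$ near the exceptional lines and by $t^\nu=0$ away from them. It maps isomorphically onto $\cC_\nu$. Let $D_P'=\{u=0\}$ be the strict transform of $D_P$. It is disjoint from $H$. From $g/t^\nu=u/v$ we get $\cO(-H)\cong\pi^*\cA(-\sum_PD'_P)$, and hence $\cO(-H)|_H\cong\cA|_{\cC_\nu}$.

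Let $\sigma$ be the canonical section of $\cO(\sum_Pd_PD_P')$ and set
$$\cM=\pi^*\cL\Big(\sum_Pd_PD'_P\Big).$$
We identify $\cM|_H$ with $\cL|_{\cC_\nu}$ by means of $\sigma$. Over a neighbourhood of $P$ we have $\cM=\cO(d_P)$ and $\sigma=u^{d_P}$, and the inclusion $\cO(-H)\subset\cO$ is the map $v:\cO(-1)\to\cO$.

For $1\le i\le\nu$, the scheme $Z_i$ is given over a neighbourhood of $P$ by $gv=0$ in $\cC_i\times\PP^1$. It is thus a comb with handle $H_i\cong\cC_i$ and with the lines $\PP^1_{B_{P,i}}$ attached. The ideal of the handle is $\bigoplus_P\cO_{\PP^1_{B_{P,i}}}(-1)$, embedded by multiplication by $v$. Indeed, on the chart $u=1$ this is the decomposition $B[v]/(gv)=B\oplus v\,(B/g)[v]$, valid for any ring $B$, and the chart $v=1$ does not meet the handle. Tensoring with $\cM^j(-H)$ gives exact sequences
\begin{equation}\label{eq-comb}
0\to\bigoplus_P\cO_{\PP^1_{B_{P,i}}}(jd_P-2)\to\cM^j(-H)|_{Z_i}\to(\cL^j\otimes\cA)|_{\cC_i}\to0.
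\end{equation}
For $j\ge1$ the left term has no $H^1$. Taking $i=j=1$ and using (b), we find $H^1(Z_1,\cM(-H))=0$. So $t$ acts surjectively on the finite $\fo$-module $H^1(Z,\cM(-H))$, and Nakayama's lemma gives
\begin{equation}\label{eq-vanish}
H^1(Z,\cM(-H))=0.
\end{equation}

\smallskip
\noindent\emph{Step 4: an approximate solution.}
Consider the Cartier divisor $G=H+Z_m$. Since $H\subset Z_\nu$, we have $G\subset Z_k$. So $t^c\sigma\,\pi^*x$ is a solution on $G$ with values in $\cM$. We modify it along the exceptional lines.

The ideal of $H$ in $G$ is $\cO(-H)|_{Z_m}$. Together with \eqref{eq-comb} for $i=m$ and $j=1$, this gives inclusions
$$\bigoplus_P\cO_{\PP^1_{B_{P,m}}}(d_P-2)\hookrightarrow\cM(-H)|_{Z_m}\hookrightarrow\cM|_G,$$
whose composite is multiplication by $v^2$. Define $F_G\in H^0(G,\cM)^{n+1}$ as the sum of $t^c\sigma\,\pi^*x$ and the image of $(\Psi_P)_P$.

We claim that $E(F_G)=0$. This is clear away from the exceptional lines. Near the line over $P$, lift $x$ and the coefficients of $\Psi_P$ to $\cO_{\cC,P}$ and call the results $\tilde x$ and $\tilde\Psi$. Then $F_G$ is the restriction of $t^c\tilde xu^{d_P}+v^2\tilde\Psi$. In the polynomial ring $\cO_{\cC,P}[u,v]$ we have
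$$E(t^c\tilde xu^{d_P}+v^2\tilde\Psi)=t^{ce}E(\tilde x)u^{ed_P}+v^2Q$$
for some vector of forms $Q$. The first summand is divisible by $t^k$, so it vanishes on $G$. Since $E(\Phi_P)=0$, the coefficients of $Q$ lie in $(g,t^m)$. Now $G$ is cut out by $t^mv$, and on $Z$ we have $gv^2=t^\nu uv$ with $\nu>m$. Hence $v^2Q$ also vanishes on $G$, and the claim follows.

As $\cM(-G)\cong\cM(-H)$, the vanishing \eqref{eq-vanish} allows us to lift $F_G$ to $F\in H^0(Z,\cM)^{n+1}$. By the claim,
\begin{equation}\label{eq-approx}
E(F)\in t^mH^0(Z,\cM^e(-H))^r.
\end{equation}
By construction and \eqref{eq-tooth}, $F$ restricts to $t^cx$ on $H$ and to $\Phi_P$ on $\PP^1_{B_{P,m}}$.

\smallskip
\noindent\emph{Step 5: the obstruction module.}
Take \eqref{eq-comb} for $i=h+1\le m$ and $j=1,e,\ell$. These sequences remain exact on global sections. The matrices $J(F)$ and $S(F)$ act on the left terms through their restrictions to the lines, and on the right terms through their restrictions to the handle. We obtain a short exact sequence of complexes
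$$0\to\bigoplus_P\Gamma(\Phi_P,\cO(-2))\to\Gamma(F,\cO(-H))\to\Gamma(t^cx,\cA)\to0,$$
in which all solutions and line bundles are restricted to $t^{h+1}=0$. The middle cohomology of the left complex is killed by $t^{c\ell}$, because the $\Phi_P$ are teeth of level $c$. That of the right complex is killed by $t^{a+c\ell}$, by (c). Therefore
\begin{equation}\label{eq-kill}
t^h\,T^1\big(F|_{Z_{h+1}},\cO(-H)|_{Z_{h+1}}\big)=0.
\end{equation}

\smallskip
\noindent\emph{Step 6: the morphism.}
By \eqref{eq-vanish}, \eqref{eq-approx} and \eqref{eq-kill}, Proposition~\ref{prop-newton} applies. It gives a solution $F'\in H^0(Z,\cM)^{n+1}$ with $F'|_H=F|_H$.

Let $U=\cC\setminus(D\cap\cC_1)$. It contains $\Sigma$, and we identify it with its preimage in $Z$. Then $H\cap U=U_\nu$, so $F'\equiv t^c\sigma x$ modulo $t^\nu$ on $U$. Hence $F''=t^{-c}F'$ is a solution on $U$, and it is congruent to $\sigma x$ modulo $t^{\nu-c}=t^{k-N}$. Since $\sigma$ is invertible along $U_1$, the entries of $F''$ have no common zero on $U_1$. So $F''$ defines a morphism to $\cX$ outside finitely many closed points of the generic fibre of $\cC$. The local rings at these points are discrete valuation rings and $\cX$ is projective, so the morphism extends to $f':U\to\cX$. It agrees with $f$ on $U_{k-N}$.
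\end{proof}

\section{Comparison of congruent fibres}\label{sec-compare}

We return to a general $\cX$ as in Setup~\ref{setup} and fix an $N$ for which Theorems~\ref{thm-points} and~\ref{thm-curves} both hold.

\begin{setup}\label{setup2}
Let $\fo,\fo'$ be test rings with fraction fields $K,K'$. Let $k>2N$ and let $\iota:\fo/t^k\to\fo'/t^k$ be an isomorphism of $\Lambda$-algebras. We call $x\in\cX(\fo)$ and $x'\in\cX(\fo')$ \emph{partners} if $\iota$ identifies their reductions modulo $t^N$.
\end{setup}

We first transport models of $\PP^1$ from $\fo$ to $\fo'$. Blow-ups of congruent models over a fixed base ring are compared in \cite{Sc25}.

\begin{lemma}\label{lem-models}
Let $\cC$ be obtained from $\PP^1_\fo$ by successively blowing up closed points. Then there are a scheme $\cC'$, obtained in the same way from $\PP^1_{\fo'}$, and an isomorphism $\cC'_k\cong\cC_k$ over $\iota$.
\end{lemma}

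\begin{proof}
By induction, suppose that $\cC'_k\cong\cC_k$ is given, and let $P\in\cC$ and $P'\in\cC'$ be corresponding closed points. Both local rings are regular of dimension two. Choose generators $w_1,w_2$ of $\fm_P$, and elements $w_1',w_2'\in\fm_{P'}$ with the same reductions modulo $t^k$. Since $t^k\in\fm_{P'}^2$, the latter generate $\fm_{P'}$. Near the two points, the blow-ups are given by $w_1v=w_2u$ and $w_1'v=w_2'u$. These equations agree modulo $t^k$. The resulting isomorphism of the reductions agrees with the given one away from $P$, so the two glue.
\end{proof}

\begin{theorem}[\bf R-equivalence]\label{thm-R}
In Setup~\ref{setup2}, there is a unique bijection $X_K(K)/R\to X_{K'}(K')/R$ that sends the class of a point to the class of each of its partners.
\end{theorem}

\begin{proof}
Since $k-N>N$, every point has a partner by Theorem~\ref{thm-points}(1). Any two partners of the same point are R-equivalent by Theorem~\ref{thm-points}(2). This defines a map $X_K(K)\to X_{K'}(K')/R$. It remains to show that directly R-equivalent points have the same image, for then the symmetric construction gives an inverse.

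Let $\PP^1_K\to X_K$ join $x_0$ to $x_1$. By elimination of indeterminacy \cite[Thm.~9.2.7]{Li02}, it extends to a morphism $f:\cC\to\cX$ with $\cC$ as in Lemma~\ref{lem-models}. The two marked points extend to sections $\tau_0,\tau_1$ of $\cC$ over $\fo$. A section of a regular model lies in the smooth locus \cite[Cor.~9.1.32]{Li02}. Take $\cC'$ from the lemma. It is flat over $\fo'$ and has the same special fibre as $\cC$, so it is smooth at the corresponding closed points. Hence the reductions of $\tau_0,\tau_1$ modulo $t^k$ lift to sections $\tau_0',\tau_1'$ of $\cC'$.

Apply Theorem~\ref{thm-curves} to $\cC'_k\cong\cC_k\to\cX$, with $\Sigma$ consisting of the closed points of $\tau_0'$ and $\tau_1'$. For the resulting morphism $f'$, the point $f'\circ\tau_i'$ is a partner of $x_i=f\circ\tau_i$. The generic fibre of $\cC'$ is $\PP^1_{K'}$, so these two partners are R-equivalent.
\end{proof}

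For zero-cycles we need curves of arbitrary genus. Here we keep the valuation ring fixed and vary only its $\Lambda$-algebra structure.

\begin{theorem}[\bf zero-cycles]\label{thm-CH}
Let $s,s':\Lambda\to\fo$ be two test ring structures on the same ring $\fo$ that agree modulo $s(t)^k$ for some $k>2N$. Let $X,X'$ be the corresponding varieties over the fraction field $K$. Then there is a degree preserving isomorphism $\CH_0(X)\to\CH_0(X')$. It sends $x_*[\Spec L]$ to $x'_*[\Spec L]$ whenever $L/K$ is finite and $x\in X(L)$ and $x'\in X'(L)$ are partners.
\end{theorem}

\begin{proof}
As $k\ge2$, the elements $s(t)$ and $s'(t)$ generate the same ideal. For a finite extension $L/K$, the valuation ring $\fo_L$ with its two structures is therefore an instance of Setup~\ref{setup2}, with $\iota$ the identity. Partners remain partners under further finite extensions.

A closed point $Q$ of $X$ is a $K(Q)$-point. Choose a partner $x'\in X'(K(Q))$ and set
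$$\theta(Q)=x'_*[\Spec K(Q)]\in\CH_0(X').$$
This is independent of the choice, because two partners are R-equivalent over $K(Q)$. Extend $\theta$ linearly to zero-cycles. If $x\in X(L)$ has image $Q$, then $x_*[\Spec L]=[L:K(Q)]\,Q$, and a partner of $Q$ induces a partner of $x$. Hence
\begin{equation}\label{eq-theta}
\theta(x_*[\Spec L])=x'_*[\Spec L]\quad\text{for all partners } x\in X(L),\ x'\in X'(L).
\end{equation}

The cycles rationally equivalent to zero are generated by the cycles $f_*\Div(\psi)$, where $C$ is a normal integral projective $K$-curve, $f:C\to X$ is a morphism and $\psi\in K(C)^\times$. Choose a flat projective model of $C$ over $\fo$, and normalize the closure of the graph of $f$. Since $\fo$ is excellent, this gives a curve $\cC$ over $\fo$ with generic fibre $C$, and a morphism $f:\cC\to\cX$ for the structure $s$. Its restriction to $\cC_k$ is also a morphism for the structure $s'$.

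Let $\Sigma$ be the set of specializations of the zeros and poles of $\psi$. Theorem~\ref{thm-curves}, applied with the structure $s'$, gives $f':U\to\cX$ with generic fibre $f':C\to X'$. If $Q$ is a zero or pole of $\psi$, then $\Spec\fo_{K(Q)}\to\cC$ factors through $U$. So the $K(Q)$-points $f(Q)$ and $f'(Q)$ are partners. By \eqref{eq-theta},
$$\theta(f_*\Div(\psi))=f'_*\Div(\psi)=0\quad\text{in }\CH_0(X').$$
Thus $\theta$ descends to $\CH_0(X)$. It preserves degrees, and by \eqref{eq-theta} the symmetric construction is inverse to it.
\end{proof}

\begin{remark}
Let $\cX$ be the universal cubic surface, let $\Lambda$ be the polynomial ring over $\ZZ$ in its coefficients and one further variable $w$, and let $t=w\Delta$ with $\Delta$ the discriminant. Send $w$ to a uniformizer $\varpi$. Theorems~\ref{thm-R} and~\ref{thm-CH} then give one integer $k$, valid for all complete discretely valued fields $K$, such that $X(K)/R$ and $\CH_0(X)$ of a smooth cubic surface over $K$ depend only on an integral equation modulo $(\varpi\Delta)^k$. Our proof gives no numerical value for $k$. It also does not compare $\CH_0$ over two different fields.
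\end{remark}

\section{Local constancy and close local fields}\label{sec-application}

It remains to put the situations of the introduction into the form of Setup~\ref{setup}.

\begin{proof}[Proof of Theorem~\ref{thm-intro}]
Let $\fo$ be the valuation ring of $K$ and $t$ a uniformizer. We may assume that $Y$ is affine and that $X$ is closed in $\PP^n_Y$. Choose generators $w_1,\dots,w_j$ of the $K$-algebra $\cO(Y)$ that vanish at $y$, and let $\Lambda=\fo[w_1,\dots,w_j]\subset\cO(Y)$. Then $\Lambda[1/t]=\cO(Y)$, and the schematic closure $\cX$ of $X$ in $\PP^n_\Lambda$ is as in Setup~\ref{setup}. Take $N$ as in \S\ref{sec-compare} and set
$$V=\{y'\in Y(K)\mid w_i(y')\in t^{2N+1}\fo\text{ for all }i\}.$$
For $y'\in V$ and $L/K$ finite, evaluation at $y$ and at $y'$ gives two test ring structures on $\fo_L$ that agree modulo $t^{2N+1}$. Theorems~\ref{thm-R} and~\ref{thm-CH} give (1) and (2).

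For the last assertion let $x_1,x_2\in X_y(K)$. Consider the pairs $(x_1',x_2')$ over points of $V$ such that $x_i'$ is a partner of $x_i$ for $i=1,2$. They form a neighbourhood of $(x_1,x_2)$ in $(X\times_YX)(K)$. By Theorem~\ref{thm-R}, such a pair is R-equivalent if and only if $(x_1,x_2)$ is.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-close}]
The subscheme $\cX$ defines a morphism from $\Spec\fo$ to the Hilbert scheme of $\PP^n_\ZZ$. Let $\Spec\Lambda_0$ be an affine open neighbourhood of the image of the closed point. It is Noetherian and contains the whole image of $\Spec\fo$. The locus over which the universal family has smooth geometrically connected fibres is open, and inside it the SRC locus is open \cite[IV.3.11]{Ko96}. So there is $\delta\in\Lambda_0$, with non-zero image in $\fo$, such that all fibres over $\Lambda_0[1/\delta]$ are SRC.

Let $\Lambda=\Lambda_0[w]$ and $t=w\delta$. The universal family over $\Lambda$ is as in Setup~\ref{setup}; take $N$ for it as in \S\ref{sec-compare}. Sending $w$ to a uniformizer $\varpi$ makes $\fo$ a test ring. Let $\mu\ge1$ be the valuation of $t$ in $\fo$ and put $k=(2N+1)\mu$.

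Now let $\fo'$, $\cX'$ and an isomorphism $\iota:\fo/\fm^k\to\fo'/(\fm')^k$ be as in the theorem. The classifying morphisms of $\cX$ and $\cX'$ agree on these quotients. So the one for $\cX'$ also factors through $\Spec\Lambda_0$. Send $w$ to a lift of $\iota(\varpi)$. Then $\fo'$ is a $\Lambda$-algebra and $\iota$ is $\Lambda$-linear. Since $\mu<k$, the valuation of $t$ in $\fo'$ is also $\mu$. Hence $\fo'$ is a test ring, so $X'$ is SRC, and $\iota$ is an isomorphism $\fo/t^{2N+1}\to\fo'/t^{2N+1}$. Theorem~\ref{thm-R} gives the bijection.
\end{proof}

\begin{thebibliography}{BDLD79}

\bibitem[BDLD79]{BDLD79} J. Becker, J. Denef, L. Lipshitz, L. van den Dries: ``Ultraproducts and approximation in local rings I'', \emph{Invent. Math.} {\bf 51}, 1979, 189--203.

\bibitem[De84]{De84} P. Deligne: ``Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$'', in \emph{Repr\'esentations des groupes r\'eductifs sur un corps local}, Hermann, 1984, 119--157.

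\bibitem[DGX26]{DGX26} Y.-H. Du, B. Guo, S.-Y. Xie: ``Analytic and algebraic Oka-1 approximation for smooth projective morphisms with rationally connected fibers'', arXiv:2609.11883.

\bibitem[El73]{El73} R. Elkik: ``Solutions d'\'equations \`a coefficients dans un anneau hens\'elien'', \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 6}, 1973, 553--603.

\bibitem[EP05]{EP05} A.J. Engler, A. Prestel: ``Valued fields'', Springer Monographs in Mathematics, Springer, 2005.

\bibitem[Go12]{Go12} A. Gournay: ``A Runge approximation theorem for pseudo-holomorphic maps'', \emph{Geom. Funct. Anal.} {\bf 22}, 2012, 311--351.

\bibitem[GHS03]{GHS03} T. Graber, J. Harris, J. Starr: ``Families of rationally connected varieties'', \emph{J. Amer. Math. Soc.} {\bf 16}, 2003, 57--67.

\bibitem[Ki99]{Ki99} M. Kisin: ``Local constancy in $p$-adic families of Galois representations'', \emph{Math. Z.} {\bf 230}, 1999, 569--593.

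\bibitem[Ko96]{Ko96} J. Koll\'ar: ``Rational curves on algebraic varieties'', Ergebnisse der Mathematik (3) {\bf 32}, Springer, 1996.

\bibitem[Ko99]{Ko99} J. Koll\'ar: ``Rationally connected varieties over local fields'', \emph{Ann. of Math.} {\bf 150}, 1999, 357--367.

\bibitem[Ko04]{Ko04} J. Koll\'ar: ``Specialization of zero cycles'', \emph{Publ. Res. Inst. Math. Sci.} {\bf 40}, 2004, 689--708; numbering as in arXiv:math/0205148.

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, S. Mori: ``Rationally connected varieties'', \emph{J. Algebraic Geom.} {\bf 1}, 1992, 429--448.

\bibitem[KS03]{KS03} J. Koll\'ar, E. Szab\'o: ``Rationally connected varieties over finite fields'', \emph{Duke Math. J.} {\bf 120}, 2003, 251--267.

\bibitem[Li02]{Li02} Q. Liu: ``Algebraic geometry and arithmetic curves'', Oxford Graduate Texts in Mathematics {\bf 6}, Oxford University Press, 2002.

\bibitem[Pi12]{Pi12} A. Pirutka: ``R-\'equivalence sur les familles de vari\'et\'es rationnelles et m\'ethode de la descente'', \emph{J. Th\'eor. Nombres Bordeaux} {\bf 24}, 2012, 461--473.

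\bibitem[Ru18]{Ru18} H. Ruddat: ``Local uniqueness of approximations and finite determinacy of log morphisms'', arXiv:1812.02195.

\bibitem[Sc25]{Sc25} J. Schrettner: ``Local constancy of reduction type and related invariants for curves in $p$-adic families'', arXiv:2508.12329.

\end{thebibliography}
\end{document}
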